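\documentclass{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\title{Exotic symplectic homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\iso}{\cong}
\newcommand{\Symp}{\mathit{Symp}}
\newcommand{\Diff}{\mathit{Diff}}
\newcommand{\Homeo}{\mathit{Homeo}}
\newcommand{\Top}{\mathit{Top}}
\newcommand{\KO}{\widetilde{\mathit{KO}}}
\newcommand{\id}{\mathit{id}}
\newcommand{\ph}{\mathit{ph}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\maketitle

\begin{abstract}
Call a homeomorphism symplectic if it is locally a uniform limit of symplectic embeddings. We show that such a homeomorphism can change the diffeomorphism type of a closed symplectic manifold, and that a noncompact manifold glued together by such homeomorphisms may have no smooth structure at all. Both examples come from Dehn twists whose vanishing cycle is reparametrized by exotic diffeomorphisms.
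\end{abstract}

\section{Introduction}

Let $X$ and $X'$ be symplectic manifolds. A homeomorphism $h: X' \to X$ is {\em symplectic} if every point has a neighbourhood on which $h$ is a uniform limit of symplectic embeddings, and the same holds for $h^{-1}$. By the Gromov--Eliashberg theorem, a diffeomorphism with that property preserves the symplectic form. A {\em topological symplectic manifold} is a (Hausdorff, second countable) manifold with an atlas whose transition maps are symplectic homeomorphisms between open subsets of $\bR^{2n}$; see \cite{bo, hls} for these notions. Darboux charts make any symplectic manifold into one. The smoothing problem asks whether every topological symplectic manifold arises in that way, and whether the smooth symplectic manifold from which it arises is unique. Both parts have a negative answer.

\begin{theorem} \label{th:unique}
There is a compact flat K\"ahler manifold $X$ of real dimension $54$, and a symplectic homeomorphism $h: X' \to X$, where $X'$ is a closed symplectic manifold not diffeomorphic to $X$.
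\end{theorem}

\begin{theorem} \label{th:exist}
There is a topological symplectic manifold whose underlying topological manifold has no smooth structure.
\end{theorem}

To our knowledge, no two symplectic manifolds were previously known to be symplectically homeomorphic without being symplectomorphic, and no topological symplectic manifold was known that does not come from a smooth one. Earlier flexibility results, such as those of Buhovsky--Opshtein \cite{bo}, concern the action of symplectic homeomorphisms on submanifolds. In the direction of rigidity, Cristofaro-Gardiner and Zhang \cite{cgz} associate a bi-Lipschitz structure to a topological symplectic manifold. Our example for Theorem \ref{th:exist} is noncompact, and we do not obtain a closed one. No attempt has been made to minimize dimensions.

The starting point is Seidel's idea \cite{seidel} of inserting an exotic diffeomorphism $f$ of the sphere into the parametrization of a vanishing cycle, which replaces the Dehn twist $\tau$ by $(T^*f)^{-1}\tau\,(T^*f)$. Dimitroglou Rizell and Evans \cite{dre} used families of commutators of $\tau$ and $T^*f$ to find nontrivial homotopy classes of symplectic automorphisms of $T^*S^m$. We take such a family, parametrized by a mod $7$ Moore space, and transplant it into Euclidean space in such a way that it stays smoothly nontrivial. This step is a form of the Milnor--Munkres pairing. A unitary version of that pairing, and a symplectic version of the Gromoll filtration, were used by Casals--Keating--Smith \cite{cks} for a nonstandard symplectic structure on the ball. Once the family lives on Euclidean space, the Alexander trick contracts it, and the contraction can be suspended to a symplectic homeomorphism.

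Sections \ref{sec:spheres} and \ref{sec:invariants} contain the differential topology, which is essentially classical. The family is built in Sections \ref{sec:twist} and \ref{sec:cotangent}, and contracted in Section \ref{sec:alexander}. The two theorems are proved in Sections \ref{sec:tori} and \ref{sec:gluing}.

\section{Homotopy spheres\label{sec:spheres}}

Write $\Top_m$ for the group of homeomorphisms of $\bR^m$ fixing the origin, and $\Top/O$ for the direct limit of the spaces $\Top_m/O_m$. This is a simply connected infinite loop space with finite homotopy groups. For $k \geq 5$, $\pi_k(\Top/O)$ is the group $\Theta_k$ of homotopy $k$-spheres, and below that range the only nonzero group is $\pi_3 = \bZ/2$ \cite{ks}. In particular, $[B,\Top/O]$ is an abelian group, on which stable maps act by composition. A class $x \in [B,\Top/O]$ has an underlying stable vector bundle $\xi(x) \in \KO(B)$, which is topologically trivial.

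Let $P^k = S^{k-1} \cup_7 e^k$ be the mod $7$ Moore space. The $7$-primary part of the stable stem $\pi_k^s$ vanishes for $0<k<11$, and that of $\pi_{11}^s$ is $\bZ/7$, with generator $\alpha_1$. The first $7$-torsion in the cokernel of the $J$-homomorphism occurs in degree $82$ \cite{toda}. Hence, by \cite{km},
\begin{equation} \label{eq:even}
\text{$\pi_k(\Top/O)$ has order prime to $7$ for even $k \leq 80$.}
\end{equation}
We will use Morlet's equivalence \cite[Theorem 4.4]{bl}, \cite[Essay V]{ks},
\begin{equation} \label{eq:morlet}
\Diff^c(\bR^6) \simeq \Omega^7(\Top_6/O_6),
\end{equation}
where the superscript $c$ stands for compact support.

\begin{lemma} \label{th:x}
There is a map $P^{32} \to \Top_6/O_6$ whose stabilization $x \in [P^{32},\Top/O]$ has $\xi(x) \neq 0$ in $\KO(P^{32}) \iso \bZ/7$.
\end{lemma}

\begin{proof}
By \eqref{eq:morlet} and \cite{cerf, km}, stabilization identifies $\pi_7(\Top_6/O_6)$ with $\Theta_7 \iso \bZ/28$. An element of order $7$ extends to a map $P^8 \to \Top_6/O_6$. Its stabilization $x_0$ is nonzero, being already so on $S^7$.

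In degrees $\leq 10$, the $7$-local homotopy groups of $\Top$ agree with those of $\Omega(G/\Top)$, where $G$ is the monoid of stable self-equivalences of spheres. So $\pi_7(\Top)_{(7)} \iso \bZ_{(7)}$ and $\pi_8(\Top)_{(7)} = 0$, which gives $[P^8,\Top] = 0$. The fibration $\Top \to \Top/O \to BO$ then shows that $\xi(x_0) \neq 0$.

For every $k \geq 3$ there is an Adams map $P^{k+12} \to P^k$, which induces an isomorphism on complex $K$-theory \cite{cn}, hence on real $K$-theory. Compose our map with $P^{32} \to P^{20} \to P^8$.
\end{proof}

The bundle $\xi(x_0)$ is Milnor's example of a topologically trivial vector bundle which is not trivial \cite[Lemma 9.1]{milnor}. The device of producing families of diffeomorphisms by composition in the target of \eqref{eq:morlet} comes from \cite{bl, css}.

\begin{lemma} \label{th:alpha}
The composition $x \circ \alpha_1 \in [P^{43},\Top/O]$ is nonzero.
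\end{lemma}

\begin{proof}
Localize at $7$. An oriented stable topological bundle $\xi$ has Sullivan's Thom class $\Delta(\xi)$ in real $K$-theory \cite[Chapter 5]{mm}. This class is natural and multiplicative. Its Pontryagin character is the cohomological Thom class times the inverse of the Hirzebruch $L$-class, up to rescaling each degree by a power of $2$. Using the stable Adams operation $\psi^3$, set
\[
\vartheta(\xi) = \psi^3\Delta(\xi)/\Delta(\xi) - 1.
\]
This vanishes if $\xi$ is topologically trivial. For vector bundles over a suspension, $\vartheta$ is additive. The expansion of $\log(y/\tanh y)$ shows that it then multiplies the degree $4k$ part of the Pontryagin character by
\begin{equation}
\vartheta_k = \pm 2^{a_k}\, (3^{2k}-1)\,(2^{2k-1}-1)\, B_{2k}/2k,
\end{equation}
where $a_k \in \bZ$, and $B_{2k}$ is the Bernoulli number. We have
\[
2^{15}-1 = 7 \cdot 31 \cdot 151, \qquad 2^{21}-1 = 7^2 \cdot 127 \cdot 337.
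\]
Moreover, $3^{16}-1$ and $B_{16} = -3617/510$ are units at $7$, and $B_{22} = 854513/138$ is integral at $7$. Therefore $\vartheta_8$ is divisible by $7$ exactly once, while $\vartheta_{11}$ is divisible by $49$.

Let $C = S^{32} \cup_{\alpha_1} e^{44}$, with cohomology generators $u_{32}, u_{44}$. Because $\alpha_1$ has $e$-invariant of order $7$ \cite{adams}, $\KO(C)$ has a basis $a,b$ with
\[
\ph(a) = u_{32} + (c/7) u_{44}, \qquad \ph(b) = u_{44},
\]
for some unit $c$. It follows that
\begin{equation} \label{eq:theta}
\vartheta(a) = \vartheta_8\, a + c\,\frac{\vartheta_{11}-\vartheta_8}{7}\, b, \qquad
\vartheta(b) = \vartheta_{11}\, b.
\end{equation}
Modulo $7$, this says that $\vartheta(a)$ is a nonzero multiple of $b$, and that $\vartheta(b) = 0$.

The mapping cone of $1 \wedge \alpha_1: P^{43} \to P^{32}$ is the suspension space $C' = P^2 \wedge (S^{30} \cup_{\alpha_1} e^{42})$. The pinch map $C' \to C$ identifies $\KO(C')$ with $\KO(C) \otimes \bZ/7$. If $x \circ \alpha_1$ were zero, $x$ would extend over $C'$, and $\xi(x)$ would extend to a topologically trivial bundle there. By Lemma \ref{th:x}, the coefficient of $a$ in that bundle would be nonzero. Then \eqref{eq:theta} shows that its image under $\vartheta$ is nonzero, a contradiction.
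\end{proof}

\section{Smoothing invariants\label{sec:invariants}}

Let $h: X' \to X$ be a homeomorphism between smooth manifolds. It identifies the topological tangent microbundles, so $TX$ and $(h^{-1})^*TX'$ are two vector bundle structures on the same microbundle. Their stable difference is a class
\begin{equation} \label{eq:mu-h}
\mu(h) \in [X,\Top/O].
\end{equation}
It vanishes for diffeomorphisms, is compatible with restriction to open subsets, and is invariant under concordance. Given three smooth structures on one topological manifold, the differences add up \cite[Essay IV]{ks}.

There is a version for families. Take a smooth manifold $M$, a finite pointed complex $B$, and a pointed map $\phi: B \to \Diff^c(M)$, together with a nullhomotopy in $\Homeo^c(M)$. Clutching with $\phi$ gives a smooth $M$-bundle over $\Sigma B$, and the nullhomotopy trivializes it topologically. By comparing vertical tangent bundles as before, one gets
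\begin{equation} \label{eq:mu-phi}
\mu(\phi) \in [\Sigma B \wedge M^+, \Top/O].
\end{equation}
Here $M^+$ is the one-point compactification (a disjoint point is added if $M$ is compact). The nullhomotopy is omitted from the notation; whenever we deform or transplant a family, it is carried along. The following properties are standard, and the first three can be read off from the definition.
\begin{itemize} \itemsep.5em
\item[(i)] If $B$ is a suspension, $\mu$ takes pointwise composition of families to addition.

\item[(ii)] Let $e_s: M \to M'$ be open embeddings, depending on a point $s$ of a finite complex $S$, and let $c: S_+ \wedge (M')^+ \to M^+$ be the associated family of collapse maps. Then the family $e_s \phi_b e_s^{-1}$, extended by the identity and parametrized by $S_+ \wedge B$, has invariant $\mu(\phi) \circ c$.

\item[(iii)] For closed $M'$, the invariant of $\phi \times \id_{M'}$ is the pullback of $\mu(\phi)$. If $B = B' \wedge S^k$, one can regard $\phi$ as a family of diffeomorphisms of $M \times \bR^k$ parametrized by $B'$, and that does not change $\mu$.

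\item[(iv)] The group $\Homeo^c(\bR^m)$ is weakly contractible by the Alexander trick. So for $M = \bR^m$, the nullhomotopy always exists and $\mu(\phi)$ does not depend on it. For $m = 6$, this invariant is the stabilization of the class corresponding to $\phi$ under \eqref{eq:morlet}.
\end{itemize}
In view of (iv), Lemma \ref{th:x} provides a family
\begin{equation} \label{eq:f}
f: P^{25} \longrightarrow \Diff^c(\bR^6) \subset \Diff(S^6), \qquad \mu(f) = x,
\end{equation}
where $S^6 = \bR^6 \cup \{\infty\}$.

\section{The Dehn twist\label{sec:twist}}

Let $\tau$ be the Dehn twist along the zero-section of $T^*S^6$, and $T^*f_b$ the symplectic automorphism induced by $f_b$. Compare the reparametrized twist with the original one:
\begin{equation} \label{eq:delta}
\delta: P^{25} \longrightarrow \Symp^c(T^*S^6), \qquad
\delta_b = (T^*f_b)^{-1}\, \tau\, (T^*f_b)\, \tau^{-1}.
\end{equation}

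\begin{lemma} \label{th:delta}
The family $\delta$ has a nullhomotopy in $\Homeo^c(T^*S^6)$, such that the restriction of $\mu(\delta)$ to a compactified cotangent fibre is $\pm 2x$.
\end{lemma}

\begin{proof}
Identify $T^*S^6$ with the complement of the antidiagonal in $S^6 \times S^6$, so that the zero-section becomes the diagonal. We may shrink the support of $\tau$ towards the diagonal as far as we like, since that is an isotopy.

Set $A_b = f_b \times f_b$. The maps $T^*f_b$ and $A_b$ agree on the diagonal. They act on its normal bundle by $(Df_b^t)^{-1}$ and $Df_b$, respectively, and polar decomposition gives a canonical path between those. By uniqueness of tubular neighbourhoods, the two families of germs along the diagonal are homotopic. For $\tau$ with small support, it follows that $\delta$ is homotopic in $\Diff^c(T^*S^6)$ to
\begin{equation} \label{eq:delta2}
b \longmapsto A_b^{-1} \tau A_b \tau^{-1}.
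\end{equation}
The Alexander trick contracts $f$, hence contracts $A$ through homeomorphisms that preserve the diagonal. Again taking the support of $\tau$ to be small, this contracts \eqref{eq:delta2} inside $\Homeo^c(T^*S^6)$.

We can compute the invariant on $S^6 \times S^6$. Properties (i) and (iii) give $\mu(A) = \mathit{pr}_1^*x + \mathit{pr}_2^*x$. By (i) and (ii), the invariant of \eqref{eq:delta2} is
\[
(\tau^{-1})^*\mu(A) - \mu(A).
\]
Restrict this to $S^6 \times \{\infty\}$, whose homology class is $(1,0)$. By the Picard--Lefschetz formula, $\tau^{-1}$ takes that class to $(1,0) \pm (1,1)$. The restriction is therefore $\pm 2x$. Finally, $S^6 \times \{\infty\}$ meets the diagonal transversally in one point. Its image under the collapse map to the $5$-connected space $(T^*S^6)^+$ is thus homotopic to a compactified fibre, up to sign.
\end{proof}

\section{Cotangent bundles\label{sec:cotangent}}

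The next step is to trade parameters for extra dimensions (compare the Gromoll filtration in \cite{cks}). Consider
\[
U = T^*(S^6 \times \bR^{11}) = T^*S^6 \times \bR^{22}.
\]
This is a vector bundle of rank $28$ over $S^6$. Let $\iota: S^{28} \to U^+$ be the inclusion of a compactified fibre.

\begin{lemma} \label{th:moser}
There is a pointed map $\Phi: P^3 \to \Symp^c(U)$, with a nullhomotopy in $\Homeo^c(U)$, such that $\mu(\Phi) \circ \iota = \pm 2x$.
\end{lemma}

\begin{proof}
Write $P^{25} = P^3 \wedge S^{22}$. After a small homotopy, $\delta$ is a family $\delta_{b,w}$ which depends smoothly on $w \in \bR^{22}$, and is the identity for large $w$. Put $D_b(v,w) = (\delta_{b,w}(v),w)$. By (iii) and Lemma \ref{th:delta}, these diffeomorphisms of $U$ have the required invariant. It remains to make them symplectic.

Let $\omega$ and $\omega_0$ be the symplectic forms of $T^*S^6$ and $\bR^{22}$, and $\Omega = \omega + K\omega_0$. The closed two-forms $\sigma_b = D_b^*\Omega - \Omega$ are compactly supported, independent of $K$, and vanish on each $T^*S^6 \times \{w\}$. Hence
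\[
(\Omega + t\sigma_b)^{17} = \textstyle\binom{17}{6} K^{11} \omega^6 \wedge \omega_0^{11} + O(K^{10}),
\]
uniformly in $b$ and $t \in [0,1]$. For large $K$, all the forms $\Omega + t\sigma_b$ are therefore symplectic.

The integral of $\sigma_b$ along $\bR^{22}$ vanishes for degree reasons. So the compactly supported Poincar\'e lemma gives primitives with compact support, depending linearly on $\sigma_b$. Moser's argument then deforms $D$, as a pointed family in $\Diff^c(U)$, to a family preserving $\Omega$. Conjugate by a dilation of $\bR^{22}$ to remove $K$.
\end{proof}

If we embedded $U$ into Euclidean space in a fixed way, the invariant would be lost, because the sphere $S^6$ bounds there. We use a family of embeddings with twisted normal framings instead.

\begin{proposition} \label{th:psi}
There is a pointed map $\Psi: P^8 \to \Symp^c(\bR^{34})$ such that $\mu(\Psi) \in [P^{43},\Top/O]$ is nonzero.
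\end{proposition}

\begin{proof}
Choose a class in $\pi_{11}(SO(11))$ which stabilizes to twice a generator of $\pi_{11}(SO) \iso \bZ$. To find one, take twice a lift of the generator to $SO(12)$, and cancel its Euler class by a multiple of $TS^{12}$. Represent the class by a map
\[
\gamma: S^5 \times S^6 \longrightarrow SO(11)
\]
such that $\gamma(s,v)$ is the identity if $s$ is the base point $s_0$, or if $v$ lies outside a fixed disc in $S^6$. Define diffeomorphisms of $S^6 \times \bR^{11}$ by $g_s(v,y) = (v,\gamma(s,v)y)$. Take a tubular neighbourhood $e: S^6 \times \bR^{11} \to \bR^{17}$ of the standard sphere. The cotangent lifts
\[
e_s = T^*(e \circ g_s): U \longrightarrow T^*\bR^{17} = \bR^{34}
\]
are open symplectic embeddings. Set
\begin{equation} \label{eq:psi}
\Psi_{s,b} = (e_s \Phi_b e_s^{-1})\,(e_{s_0} \Phi_b e_{s_0}^{-1})^{-1}.
\end{equation}
This is the identity if $s$ or $b$ is the base point, so it is parametrized by $S^5 \wedge P^3 = P^8$.

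Let $c_s: S^{34} \to U^+$ be the collapse map of $e_s$. Then $c_s = (T^*g_s)^{-1} \circ c_{s_0}$. Since $P^3$ is a suspension, (i) and (ii) show that $\mu(\Psi) = \mu(\Phi) \circ d$, where $d: S^5 \wedge S^{34} \to U^+$ is the stable difference between $(c_s)$ and the constant family $c_{s_0}$.

The map $T^*g_s$ acts on $\bR^{22}$ by $\gamma \oplus \gamma$, and translates the fibres of $T^*S^6$ by a term involving the derivative of $\gamma$. Scaling that term to zero is an isotopy through diffeomorphisms. What is left is a family of automorphisms of the vector bundle $U \to S^6$, supported over a disc. The part of $U$ lying over the interior of that disc has one-point compactification $S^{34}$, onto which $c_{s_0}$ collapses with degree $\pm 1$. By definition of the $J$-homomorphism, we get
\begin{equation}
d = \pm\, \iota \circ J(\gamma \oplus \gamma), \qquad J(\gamma \oplus \gamma) \in \pi_{11}^s.
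\end{equation}
Now $\gamma \oplus \gamma$ is four times a generator of $\pi_{11}(SO)$, and the image of $J$ in that degree is $\bZ/504$ \cite{adams}. The $7$-primary part of $J(\gamma \oplus \gamma)$ is therefore a nonzero multiple of $\alpha_1$. By Lemma \ref{th:moser}, $\mu(\Psi)$ is $x \circ \alpha_1$ times a unit mod $7$. Lemma \ref{th:alpha} completes the proof.
\end{proof}

\section{The Alexander trick\label{sec:alexander}}

Let $\lambda$ be the radial primitive of the symplectic form on $\bR^{2n}$. Take a manifold $Q$, and a smooth family $(\phi_q)_{q \in Q}$ of symplectic automorphisms of $\bR^{2n}$, all supported in a ball of radius $<1/2$ around the origin. For $F(z,q) = \phi_q(z)$, one can write
\begin{equation} \label{eq:action}
F^*\lambda - \lambda = dS + A.
\end{equation}
Here $S(z,q)$ is a function, and $A(z,q) \in T_q^*Q$ is a one-form vanishing in $z$-direction; both are zero for $z$ outside the ball. To obtain them, let $S(\cdot,q)$ be the compactly supported primitive of $\phi_q^*\lambda - \lambda$, and let $A$ be the remainder. It follows from \eqref{eq:action} that the {\em suspension}
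\begin{equation} \label{eq:suspension}
\hat\phi(z,q,p) = (\phi_q(z),\, q,\, p - A(z,q))
\end{equation}
is a symplectic automorphism of $\bR^{2n} \times T^*Q$, with the form $d\lambda + dp \wedge dq$.

Now let $Q = Y$ be a closed flat manifold. Its translation lattice has a dual lattice, which is invariant under holonomy and defines a bundle of lattices $\Lambda \subset T^*Y$. The quotient $T^*Y/\Lambda$ is a compact flat K\"ahler manifold. Embed our ball into $T^{2n} = \bR^{2n}/\bZ^{2n}$. Then \eqref{eq:suspension} defines a symplectic automorphism $\hat\phi$ of
\[
X_0 = T^{2n} \times T^*Y/\Lambda.
\]
Consider the product and the symplectic mapping torus,
\begin{equation} \label{eq:two}
\begin{aligned}
& X = X_0 \times \bR/\bZ \times \bR/\bZ, \\
& X' = (X_0 \times \bR \times \bR/\bZ)\,/\,(u,r+1,s) \sim (\hat\phi(u),r,s).
\end{aligned}
\end{equation}
In both cases, the last two coordinates are $(r,s)$, and they contribute $ds \wedge dr$ to the symplectic form.

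\begin{lemma} \label{th:homeo}
There is a symplectic homeomorphism $h: X' \to X$.
\end{lemma}

\begin{proof}
Take a smooth function $t: [0,1] \to [0,1]$ which vanishes exactly on $[0,1/3]$, and equals $1$ near $r = 1$. Where $t = t(r)$ is positive, set
\begin{equation} \label{eq:h}
h(z,q,p,r,s) = \big(\, t\phi_q(z/t),\; q,\; p - t^2A(z/t,q),\; r,\; s + 2tt'S(z/t,q) \,\big)
\end{equation}
for $z$ in the ball. Let $h$ be the identity at all other points with $r \in [0,1]$.

Each coordinate is displaced by $O(t)$ in \eqref{eq:h}, so $h$ is continuous. It is bijective on each level set of $r$. Near $r = 0$ it is the identity, and near $r = 1$ it is $\hat\phi \times \id$. It therefore defines a homeomorphism $X' \to X$, which is a symplectomorphism near $r \in \bZ$.

The pullback of $\lambda$ by $(w,t) \mapsto tw$ is $t^2\lambda$. So where $t > 0$, the counterpart of \eqref{eq:action} for the family $z \mapsto t\phi_q(z/t)$, with parameters $(q,r)$, reads
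\[
t^2(dS + A) = d(t^2S) + \big(t^2A - 2tt'S\, dr\big),
\]
with $S$ and $A$ evaluated at $(z/t,q)$. This shows that \eqref{eq:h} is the suspension of that family, hence symplectic.

Replace $t$ by the everywhere positive function $t + \epsilon(1-t)$. By the same computation, \eqref{eq:h} then defines a symplectomorphism $h_\epsilon$ of the entire region $\{0<r<1\}$. The formula depends continuously on $(t,t')$, including at $t = 0$, and all variables range over compact sets. Hence $h_\epsilon \to h$ uniformly as $\epsilon \to 0$, and likewise for the inverses.
\end{proof}

\begin{remark}
The map $h$ is a smooth symplectomorphism away from $\{z = 0,\ r = 1/3\}$. Moreover, $X'$ is covered by two open sets, on each of which $h$ is a uniform limit of symplectomorphisms.
\end{remark}

\section{Construction via mapping tori\label{sec:tori}}

Using mapping tori to put symplectic structures on exotic smoothings was proposed by Hajduk and Tralle \cite{ht}, in the case of tori. Since our family is parametrized by a Moore space, we need a flat manifold with $7$-torsion in its homology.

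Let $\zeta$ be a primitive seventh root of unity. Multiplication by $\zeta$ is an orientation-preserving automorphism of order $7$ of the six-torus $(\bZ[\zeta] \otimes \bR)/\bZ[\zeta]$, and an isometry for a suitable flat metric. Its mapping torus $N$ is a closed oriented flat $7$-manifold, with
\[
H_1(N) \iso \bZ \oplus \bZ[\zeta]/(1-\zeta) \iso \bZ \oplus \bZ/7.
\]

\begin{lemma} \label{th:split}
There is a map $N \to P^6$ which has a stable right inverse after localizing at $7$.
\end{lemma}

\begin{proof}
By Poincar\'e duality, the torsion subgroup of $H_5(N)$ is $\bZ/7$. Choose a class in $H^5(N;\bZ/7)$ which is nonzero on that subgroup. The map $P^6 \to K(\bZ/7,5)$ is more than $7$-connected, so the class lifts to a map $N \to P^6$. In this range of degrees, $7$-local stable homotopy agrees with homology. An element of order $7$ in $H_5(N)$ therefore gives a $7$-local stable map $P^6 \to N$. The composition $P^6 \to N \to P^6$ is a homology isomorphism, hence an equivalence.
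\end{proof}

Take $Y = N \times T^2$, which maps to $P^6 \wedge S^2 = P^8$. Pull back the family $\Psi$ from Proposition \ref{th:psi} by that map. Conjugate it by a dilation to make the supports small, and approximate it by a smooth family $(\phi_q)_{q \in Y}$. Section \ref{sec:alexander}, with $2n = 34$, now yields closed symplectic manifolds $X$ and $X'$ of dimension $34 + 18 + 2 = 54$, and a symplectic homeomorphism $h: X' \to X$. The manifold $X$ is flat K\"ahler.

\begin{lemma} \label{th:mu}
The class $\mu(h) \in [X,\Top/O]$ is nonzero, and its order is a power of $7$.
\end{lemma}

\begin{proof}
Multiply $A$ and $S$ in \eqref{eq:suspension} and \eqref{eq:h} by a parameter going from $1$ to $0$. The gluing map of $X'$ remains a diffeomorphism, and $h$ remains a homeomorphism, so this is a concordance. At its end, $X'$ has become the pullback to $T^*Y/\Lambda \times T^2$ of the $T^{34}$-bundle over $\Sigma P^8$ defined by $\Psi$, and $h$ has become the trivialization given by the Alexander trick. Hence $\mu(h) = \pm \mu(\Psi) \circ \kappa$, where
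\begin{equation} \label{eq:kappa}
\kappa: X \longrightarrow T^{34} \times N \times T^2 \times S^1 \longrightarrow S^{34} \wedge P^6 \wedge S^2 \wedge S^1 = P^{43}.
\end{equation}
The first map forgets $p$ and $s$, and has a section. The top cell of a torus splits off stably. Together with Lemma \ref{th:split}, this shows that $\kappa$ has a $7$-local stable right inverse. It is therefore injective on the finite $7$-group $[P^{43},\Top/O]$, and the result follows from Proposition \ref{th:psi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:unique}]
We use two rigidity properties of a closed flat manifold $X$ of dimension $\geq 5$. By Bieberbach's theorem \cite{charlap}, every self-homotopy equivalence is homotopic to an affine diffeomorphism. By Farrell--Jones \cite{fj}, every self-homotopy equivalence of $X \times [0,1]$ which is a homeomorphism on the boundary is homotopic rel boundary to a homeomorphism. In particular, a homeomorphism of $X$ homotopic to the identity is topologically pseudo-isotopic to the identity.

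Suppose that $g: X \to X'$ is a diffeomorphism. After composing with an affine map, we may assume that $h \circ g$ is homotopic, hence pseudo-isotopic, to the identity. Then $\mu(h) = \mu(h \circ g) = 0$, contradicting Lemma \ref{th:mu}.
\end{proof}

\begin{remark}
The argument applies equally to $X \times T^{2k}$ and $X' \times T^{2k}$. This gives examples in every even dimension $\geq 54$.
\end{remark}

\section{Construction via gluing\label{sec:gluing}}

Write $X_1 = X$ and $X_2 = X'$. We will embed these into larger symplectic manifolds over which $\mu(h)$ does not extend, and then glue those manifolds together using $h$.

\begin{lemma} \label{th:trivial}
Both $TX_i$ are stably trivial as complex vector bundles, and both symplectic forms have rational cohomology classes.
\end{lemma}

\begin{proof}
The holonomy of $Y$ preserves orientation and factors through $\bZ$. So $TY$ is trivial, and hence so is $TX$. The class of the symplectic form of $X$ is rational, since it becomes integral on the covering torus. The map $h$ is a symplectomorphism outside the submanifold $\{z = 0\}$ of codimension $34$, so it identifies the classes of the two symplectic forms.

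The $(p,s)$-directions form a trivial isotropic subbundle $I \subset TX'$, and
\[
TX' \iso (I^\perp/I) \oplus (I \otimes \bC).
\]
The first summand is the tangent bundle in $T^{34}$-direction. It is obtained from the trivial bundle by clutching with the derivative of $\phi$. After trivializing $\phi$ topologically, we see that it is the pullback by $\kappa \circ h$ of a complex vector bundle on $P^{43}$. The reduced integral cohomology of $P^{43}$ is concentrated in odd degree, so $\tilde{K}^0(P^{43}) = 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:exist}]
Multiply both symplectic forms by the same integer to make their classes integral. By the Gromov--Tischler theorem \cite{tischler}, both $X_i$ then embed symplectically into $\bC P^k$, for large $k$. Take a complex vector bundle over $\bC P^k$ whose sum with $T\bC P^k$ is trivial. A small open disc bundle $W$ in it carries a symplectic form which extends the Fubini--Study form, and for which $TW$ is a trivial complex bundle.

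Let $2l$ be the codimension of $X_i$ in $W$; by taking $k$ large, we can assume that $2l \geq 60$. By Lemma \ref{th:trivial}, the symplectic normal bundles of the $X_i$ are stably trivial, hence trivial. The symplectic neighbourhood theorem gives embeddings
\[
X_i \times \bar{V} \subset W,
\]
where $\bar{V}$ is the closure of a small open ball $V \subset \bR^{2l}$, and the product carries the split symplectic form.

Let $H_1, H_2 \subset \partial V$ be two opposite closed hemispheres, and set
\[
W_i = W \setminus (X_i \times H_i).
\]
These are symplectic manifolds, containing $X_i \times V$ as open subsets. Define
\begin{equation} \label{eq:z}
Z = W_1 \cup_{h \times \id} W_2,
\end{equation}
by identifying $X_2 \times V$ with $X_1 \times V$. The graph of the gluing map is closed in $W_2 \times W_1$. Indeed, any additional limit point would have its $\bar{V}$-coordinate in $\partial V = H_1 \cup H_2$, and so would be missing from one of the factors. Therefore $Z$ is Hausdorff. Since $h \times \id$ is a symplectic homeomorphism, the Darboux charts of $W_1$ and $W_2$ make $Z$ into a topological symplectic manifold.

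Suppose that $Z$ has a smooth structure. Comparing it with the given smooth structure of $W_i$ yields classes $\theta_i \in [W_i,\Top/O]$. Restrict them to $X \times \{0\}$ in the overlap. By additivity of \eqref{eq:mu-h},
\begin{equation} \label{eq:difference}
\theta_1|X - \theta_2|X = \pm \mu(h).
\end{equation}

Now $H_i$ is a disc, so $W_i$ is homotopy equivalent to $W \setminus X_i$, and the inclusion $W_i \to W \simeq \bC P^k$ is $(2l-1)$-connected. Since $X$ has dimension $54$, each of the maps $X \to W_i$ factors up to homotopy through $\bC P^{27}$. By \eqref{eq:even}, the finite group $[\bC P^{27},\Top/O]$ has order prime to $7$. The left hand side of \eqref{eq:difference} thus has order prime to $7$, which contradicts Lemma \ref{th:mu}.
\end{proof}

\end{document}
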